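\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Amenable algebras containing a free polynomial]{On the amenable algebras containing a polynomial in free random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the position, inside a tracial free product $M=M_1*\cdots*M_d$, of a selfadjoint polynomial $P(a)$ in selfadjoint elements $a_i\in M_i$. We require only that the distributions of the $a_i$ have no atoms and that $P$ involve at least two of its variables. Write $P=f(Q)$, where $Q$ is selfadjoint and $f$ is a polynomial in one variable of the largest possible degree. We prove that every amenable von Neumann subalgebra of $M$ containing $P(a)$ is contained in the abelian algebra generated by $Q(a)$. This algebra is therefore maximal amenable, and it is the relative commutant of $P(a)$. We also determine when two such algebras are unitarily conjugate. The proof combines linearization with a form of matrix subordination that applies to eigenvectors at points inside the spectrum. The results generalize theorems about the radial element of a free group and about weighted sums of semicircular elements.
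\end{abstract}

\maketitle

\section{Introduction}

Let $M_1,\dots,M_d$, $d\ge2$, be von Neumann algebras with faithful normal tracial states, and let $M$ be their free product. Consider an operator $P(a)=P(a_1,\dots,a_d)$, where:
\begin{enumerate}
\item[(a)] each $a_i$ is a selfadjoint element of $M_i$;
\item[(b)] the distribution of each $a_i$ has no atoms;
\item[(c)] $P$ is a selfadjoint noncommutative polynomial that involves at least two of its variables.
\end{enumerate}
Which elements of $M$ commute with $P(a)$? More generally, which amenable von Neumann subalgebras of $M$ contain $P(a)$?

These questions go back to Popa's theorem \cite{Popa} that a generator of a free group generates a maximal amenable subalgebra of the group factor. For operators that mix the free factors, answers are known when $P$ is linear and the distributions are special. If $u_1,\dots,u_d$ are free Haar unitaries, the algebra generated by $\sum_i(u_i+u_i^*)$ is maximal abelian by a result of Pytlik \cite{Pyt}. It is maximal amenable by a result of Cameron, Fang, Ravichandran, and White \cite{CFRW}; see also \cite{Wen}. Boutonnet and Popa \cite{BP} proved maximal amenability for weighted sums of semicircular elements $a_i\in M_i$, and classified the resulting algebras up to unitary conjugacy. When $M$ is a free group factor, the solution of the Peterson--Thom conjecture \cite{Hayes,BCa,BoCo} shows that $P(a)$ lies in a unique maximal amenable subalgebra, but it does not identify that subalgebra. We are not aware of an answer for $a_1+a_2$ with general distributions, or for the commutator of two semicircular elements.

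This paper answers both questions under (a)--(c). By Bergman's theorem \cite{Ber}, the polynomials that commute with $P$ form an algebra $\C[Q]$. We show that the von Neumann algebra generated by $Q(a)$ contains every amenable subalgebra of $M$ that contains $P(a)$. In particular, Bergman's description of the centralizer remains valid in $M$. The algebras generated by $Q(a)$ and $Q'(a)$ are unitarily conjugate precisely when, up to an affine change, $Q$ and $Q'$ have the same eigenvalues on all tuples of matrices. One consequence is a quantum ergodicity property for the eigenvectors of polynomials in asymptotically free matrices. The precise statements are in Section \ref{sec:main}.

The method shares its starting point, linearization, with the work of Belinschi, Bercovici, and Capitaine \cite{BBC} on outliers. They linearize the polynomial and use matrix subordination, so that each variable interacts with the others only through a matrix of fixed size. The outliers are then the zeros of a determinant of fixed size. We establish directly an analogous reduction for eigenvectors whose eigenvalue lies inside the spectrum. The only obstruction is a spike of one of the variables, and such spikes are confined to a null set. A determinant of fixed size then tells us which pairs of points of the spectrum can be connected by an element of an amenable algebra.

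Several other ideas have earlier sources. Central states were used to prove maximal amenability by Boutonnet and Carderi \cite{BoCa} and by Ozawa \cite{Oz}. Generalized eigenspaces on trees and their realizations on the boundary are studied in \cite{FTS,HKS}. The correspondence between intertwiners and fixed points of a transfer operator comes from \cite{BJKW}. Our dimension counts are in the spirit of \cite{Cohn,SS}. We do not treat distributions with atoms, infinitely many variables (which \cite{BP} allows), or general elements of the group algebra of a free group.

\section{Notation and preliminaries on free products}

A \emph{subalgebra} of $M$ is a von Neumann subalgebra containing the unit. We denote by $\tau$ the trace of $M$, by $E_B$ the trace-preserving conditional expectation onto a subalgebra $B$, and by $W^*(\cdot)$ the subalgebra generated by a set. The algebra of bounded operators on a Hilbert space $H$ is $\mathcal B(H)$. A subalgebra $B$ is \emph{amenable} if there is a conditional expectation of $\mathcal B(L^2(B))$ onto $B$. Abelian algebras are amenable.

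A \emph{reduced word} is a product of elements of trace zero in the algebras $M_i$, with consecutive letters taken from different algebras. Let $q_i$ be the projection of $L^2(M)$ onto the closed span of the reduced words whose first letter is in $M_i$, and set $p_i=1-q_i$. Freeness gives
\begin{equation}\label{rel}
q_iq_j=0\quad(i\ne j),\qquad p_iyp_i=\tau(y)p_i\quad(y\in M_i).
\end{equation}
Amenability is used only through the following standard construction.

\begin{lemma}\label{gns}
Let $B\subset M$ be an amenable subalgebra. There exist a unital $*$-representation of $\mathcal B(L^2(M))$ on a Hilbert space $\cK$, a normal $*$-antirepresentation $\rho$ of $B$ that commutes with it, and a vector $\Xi\in\cK$, such that
$$
\langle y\Xi,\Xi\rangle=\tau(y),\quad y\in M,\qquad \rho(b)\Xi=b\Xi,\quad b\in B.
$$
\end{lemma}

\begin{proof}
Compress to $L^2(B)$ and then apply a conditional expectation onto $B$. The result is a conditional expectation $\Phi\colon\mathcal B(L^2(M))\to B$ that extends $E_B$. Let $(\cK,\Xi)$ be the GNS representation of $\tau\circ\Phi$, and define $\rho(b)c\Xi=cb\Xi$. We have $\|cb\Xi\|^2=\tau(b^*\Phi(c^*c)b)\le\|b\|^2\|c\Xi\|^2$, so $\rho(b)$ is bounded. The formula $\langle\rho(b)c\Xi,c'\Xi\rangle=\tau(\Phi(c'^*c)b)$ shows that $\rho$ is normal and preserves adjoints.
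\end{proof}

Thus $y\mapsto y\Xi$ extends to an isometry from $L^2(M)$ to $\cK$ which intertwines left multiplication by $M$ and right multiplication by $B$.

Write $\cP=\C\langle X_1,\dots,X_d\rangle$, with $X_i^*=X_i$, and let $\cP_m$ be the space of polynomials of degree at most $m$. A nonconstant polynomial is \emph{irreducible} if it is not a product of two nonconstant polynomials. It is \emph{indecomposable} if it is not of the form $f(h)$ with $h\in\cP$, $f\in\C[x]$, and $\deg f\ge2$. We use the following known results.

\begin{thm}\label{known}
\begin{enumerate}
\item[(1)] {\rm(Bergman \cite{Ber})} The centralizer in $\cP$ of a nonconstant polynomial has the form $\C[Q]$ for some $Q\in\cP$.
\item[(2)] {\rm(Vol\v ci\v c \cite{Vol})} If $Q$ is indecomposable, then $Q-s$ is irreducible for all but finitely many $s\in\C$.
\item[(3)] {\rm(Vol\v ci\v c \cite{Vol})} If $Q(Y)$ and $Q'(Y)$ have the same eigenvalues for every $N$ and every $Y\in M_N(\C)^d$, then $QR=RQ'$ for some nonzero $R\in\cP$.
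\item[(4)] {\rm(Amitsur; see \cite[Section 3.2]{Row})} If $h\in\cP$ is nonzero and $N$ is sufficiently large, then $\det h(Y)$ does not vanish identically on $M_N(\C)^d$.
\item[(5)] {\rm(Shlyakhtenko and Skoufranis \cite{SS})} A nonconstant selfadjoint polynomial in free selfadjoint variables whose distributions have no atoms has a distribution without atoms.
\end{enumerate}
\end{thm}

\section{Description of the model}

The following assumptions are in force from now on.
\begin{itemize}
\item[(A1)] $(M,\tau)$ is the tracial free product of $M_1,\dots,M_d$, with $d\ge2$.
\item[(A2)] $a_i\in M_i$ is selfadjoint and its distribution $\mu_i$ has no atoms.
\item[(A3)] $P\in\cP$ is selfadjoint and does not belong to any of the algebras $\C[X_i]$.
\end{itemize}
We set $M_0=W^*(a_1,\dots,a_d)$. The centralizer $\C[Q]$ of $P$ is closed under adjoints, so $Q^*\in\C Q+\C$ and we may choose $Q$ selfadjoint. We call $Q$ a \emph{root} of $P$. It satisfies (A3), and $P=f(Q)$ for a real polynomial $f$. It is also indecomposable, because $Q=g(h)$ implies that $h$ commutes with $P$. We denote by $\cE_Q$ the finite set of real numbers $s$ for which $Q-s$ is not irreducible.

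By Theorem \ref{known}(5), $P(a)$ has no eigenvectors in $L^2(M)$. It does have eigenvectors in other representations, which we now describe. Let $\cC\subset\mathcal B(L^2(M))$ be the separable unital $C^*$-algebra generated by the operators $a_i$ and $q_i$. A \emph{$\cC$-space} is a Hilbert space $K$ with a unital $*$-representation of $\cC$. We omit the representation from the notation, and we write $hv$ for $h(a)v$ when $h\in\cP$ and $v\in K$.

Let $K_i$ be the closed span of the vectors $g(a_i)k$, where $g$ is a polynomial and $k\in p_iK$. By \eqref{rel}, the map $g\otimes k\mapsto g(a_i)k$ identifies $K_i$ with
$$
L^2(\mu_i)\otimes p_iK=L^2(\mu_i;p_iK).
$$
If $(\varphi_{i,k})_{k\ge0}$ are the orthonormal polynomials of $\mu_i$, then the projection onto $K_i$ is the strong sum
\begin{equation}\label{ei}
e_i=\sum_{k\ge0}\varphi_{i,k}(a_i)\,p_i\,\varphi_{i,k}(a_i).
\end{equation}
It commutes with $a_i$. For $v\in K$, we denote by $x\mapsto v_i(x)\in p_iK$ the function that represents $e_iv$. Then
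$$
(a_iv)_i(x)=xv_i(x),\qquad p_iv=\int v_i(x)\,d\mu_i(x).
$$
If $T$ commutes with $\cC$, then $T$ commutes with $e_i$ and $(Tv)_i(x)=Tv_i(x)$.

A vector $v$ is \emph{regular} if $\cP v\subset K_i$ for every $i$. The regular vectors form a closed subspace, invariant under $\cP$ and under the commutant of $\cC$. In Sections \ref{sec:lin}, \ref{sec:sub}, and \ref{sec:rig}, $K$ denotes a separable $\cC$-space.

\section{Linearization}\label{sec:lin}

Given a finite dimensional subspace $F\subset K$, we set
$$
F^i=\{v\in F:a_iv\in F\},\qquad \delta(F)=\dim F-\sum_{i=1}^d\dim F^i.
$$
Arrange a basis of $F$ in a column $w$. Each vector in a basis of $F^i$ yields a linear equation for $w$ involving only $a_i$. Together, these equations read
$$
\Big(\gamma_0\otimes1+\sum_i\gamma_i\otimes a_i\Big)w=0,
$$
where the scalar matrices $\gamma_j$ have $\dim F$ columns and $\sum_i\dim F^i$ rows. Accordingly, we say that $F$ is \emph{square} if $\delta(F)=0$. To linearize a polynomial equation $h\xi=0$ is to place $\xi$ in a square subspace. We show first that there can never be more rows than columns.

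Fix representatives of the functions $v_i$ for $v$ in a basis of $F$, and extend the choice linearly. Set $F_i(x)=\{v_i(x):v\in F\}$. We denote by $\Pi$ the projection onto $F$, and by $\Pi_i$ the projection onto
$$
\{v\in K_i:v_i(x)\in F_i(x)\text{ for $\mu_i$-almost every }x\}.
$$
For $k\in p_iK$, the value at $x$ of the function $\Pi_ik$ is the projection of $k$ onto $F_i(x)$.

\begin{prop}\label{count}
We have $\delta(F)\ge0$. If $F$ is square, then for every $i$:
\begin{enumerate}
\item[(1)] $(q_1+\cdots+q_d)v=v$ for $v\in F$;
\item[(2)] $\Pi_ip_i=\Pi p_i$;
\item[(3)] for $\mu_i$-almost every $x$, the kernel of the map $v\mapsto v_i(x)$ on $F$ equals $(a_i-x)F^i$.
\end{enumerate}
\end{prop}

\begin{proof}
For almost every $x$, the kernel in (3) contains $(a_i-x)F^i$. This space has the same dimension as $F^i$ unless $F$ contains an eigenvector of $a_i$ with eigenvalue $x$. There are finitely many such $x$, and $\mu_i$ has no atoms. Hence
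$$
\dim F_i(x)\le\dim F-\dim F^i\quad\text{almost everywhere}.
$$
Since $p_i\le e_i$ and $e_iF$ lies in the range of $\Pi_i$, we have $p_i\Pi=p_i\Pi_i\Pi$. Summing $\|\Pi_ik\|^2$ over an orthonormal basis of $p_iK$ shows that the Hilbert--Schmidt norm of $p_i\Pi_i$ satisfies $\|p_i\Pi_i\|_2^2=\int\dim F_i(x)\,d\mu_i(x)$. Finally, $\sum_ip_i\ge d-1$ because the projections $q_i$ are mutually orthogonal. Therefore
$$
(d-1)\dim F\le\sum_i\|p_i\Pi_i\Pi\|_2^2\le\sum_i\|p_i\Pi_i\|_2^2\le\sum_i(\dim F-\dim F^i).
$$
This says that $\delta(F)\ge0$. If $\delta(F)=0$, all three inequalities are equalities. The first gives (1) and the third gives (3). The second gives $p_i\Pi_i=p_i\Pi_i\Pi=p_i\Pi$, which is the adjoint of (2).
\end{proof}

\begin{lemma}\label{stable}
If $F$ and $F'$ are square, then so are $F+F'$, $F\cap F'$, and $F+a_iF$. So is $TF$, for every invertible operator $T$ that commutes with $\cC$.
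\end{lemma}

\begin{proof}
We have $(F+F')^i\supset F^i+F'^i$ and $(F\cap F')^i=F^i\cap F'^i$. It follows that $\delta(F+F')+\delta(F\cap F')\le\delta(F)+\delta(F')$. Next, $\dim(F+a_iF)=2\dim F-\dim F^i$ and $(F+a_iF)^i\supset F$, so $\delta(F+a_iF)\le\delta(F)$. Also $\delta(TF)=\delta(F)$. The lemma follows because $\delta\ge0$.
\end{proof}

The next observation is a form of the division algorithm in $\cP$; compare \cite[Chapter 2]{Cohn}.

\begin{lemma}\label{division}
Let $J\subset\cP$ be a nonzero finite dimensional subspace, let $h$ be a nonzero element of $J$ of minimal degree, and set $J^i=\{g\in J:X_ig\in J\}$. Then $\dim J-\sum_i\dim J^i\ge1$. If equality holds, then $J\subset\cP h$.
\end{lemma}

\begin{proof}
The subspaces $X_iJ^i$ of $J$ are linearly independent. Their sum does not contain $h$, by minimality of the degree. This proves the inequality. If equality holds, every nonzero $g\in J$ can be written as $ch+\sum_iX_ig_i$ with $c\in\C$ and $g_i\in J$. Since $\deg g_i<\deg g$, induction on the degree shows that $g\in\cP h$.
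\end{proof}

\begin{prop}\label{linear}
Let $\xi\in K$ and $h_0\in\cP$ be nonzero, and suppose that $h_0\xi=0$. Then $\cP_m\xi$ is square for every $m\ge\deg h_0$. If $h_0$ is irreducible, then the annihilator of $\xi$ in $\cP$ is $\cP h_0$, and every nonzero square subspace of $\cP\xi$ contains $\xi$.
\end{prop}

\begin{proof}
Let $I$ be the annihilator of $\xi$, and set $I_m=I\cap\cP_m$. Fix $m\ge\deg h_0$. We have $(\cP_m\xi)^i\supset\cP_{m-1}\xi$ and $\dim\cP_m=1+d\dim\cP_{m-1}$. Thus
$$
0\le\delta(\cP_m\xi)\le1-(\dim I_m-d\dim I_{m-1}).
$$
Since $(I_m)^i=I_{m-1}$, Lemma \ref{division} shows that the right side is at most $0$. Consequently $\cP_m\xi$ is square, and
\begin{equation}\label{equal}
(\cP_m\xi)^i=\cP_{m-1}\xi,\qquad\dim I_m-d\dim I_{m-1}=1.
\end{equation}
The equality case of Lemma \ref{division}, applied for all large $m$, gives $I=\cP h$ for some $h$. This polynomial is not constant because $\xi\ne0$. If $h_0$ is irreducible, it must be a scalar multiple of $h$.

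Suppose now that $h_0$ is irreducible and that $G\subset\cP\xi$ is a nonzero square subspace. Choose $m\ge\deg h_0$ with $G\subset\cP_m\xi$, and set $J=\{g\in\cP_m:g\xi\in G\}$. Then $\dim J=\dim G+\dim I_m$. By \eqref{equal}, $G^i\subset\cP_{m-1}\xi$, and therefore $\dim J^i\ge\dim G^i+\dim I_{m-1}$. It follows that $\dim J-\sum_i\dim J^i\le\delta(G)+1=1$. By Lemma \ref{division}, $J\subset\cP h_1$ for some $h_1\in J$. Since $h_0\in J$, the polynomial $h_1$ is either a multiple of $h_0$ by a scalar or a nonzero constant. The first alternative would give $G=0$. Hence $1\in J$, that is, $\xi\in G$.
\end{proof}

\begin{lemma}\label{fitting}
If the left $\cP$-modules $\cP/\cP h$ and $\cP/\cP h'$ are isomorphic, then for each $N$ there is a constant $c_N\ne0$ such that $\det h(Y)=c_N\det h'(Y)$ for all $Y\in M_N(\C)^d$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the ring of polynomials in the entries of $Y$. Right multiplication by the matrices $Y_i$ makes the rows $\mathcal R^N$ into a right $\cP$-module. The $\mathcal R$-module $\mathcal R^N\otimes_{\cP}(\cP/\cP h)$ is presented by the square matrix $h(Y)$, so its zeroth Fitting ideal is generated by $\det h(Y)$. Isomorphic modules have the same Fitting ideals \cite[Section 20.2]{Eis}, and the units of $\mathcal R$ are the nonzero constants.
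\end{proof}

\section{Subordination}\label{sec:sub}

We recall the classical picture as motivation. Let $\beta,\gamma_1,\dots,\gamma_d\in M_n(\C)$, with $\gamma_i$ selfadjoint and $\Im\beta>0$. Set $R=(\beta\otimes1-\sum_i\gamma_i\otimes a_i)^{-1}$ and $G=(\mathrm{Id}\otimes\tau)(R)$. Matrix subordination \cite{V2000,BMS} provides $\omega_i\in M_n(\C)$ such that, with $p_i$ applied to each entry,
$$
R=(\omega_i\otimes1-\gamma_i\otimes a_i)^{-1}G^{-1}p_iR.
$$
The span $F\subset L^2(M)$ of the entries of $R$ therefore satisfies
\begin{equation}\label{subord}
F\subset L^2(\mu_i)\otimes p_iF,\qquad i=1,\dots,d.
\end{equation}
In \cite{BBC}, the outliers produced by a spike $\theta$ of the $i$th variable are found from the poles of $(\omega_i-\theta\gamma_i)^{-1}$.

We need \eqref{subord} for eigenvectors at real points of the spectrum, where we have no control over the boundary values of $\omega_i$. We prove it directly. It can fail only in the presence of a spike located in the Borel set
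$$
\Theta_i=\Big\{\theta\in\R:\int\frac{d\mu_i(x)}{(x-\theta)^2}<\infty\Big\}.
$$
This set contains the complement of the support of $\mu_i$, and it may also meet the support. However,
\begin{equation}\label{null}
\mu_i(\Theta_i)=0.
\end{equation}
Indeed, an interval of length $\varepsilon$ containing a point at which the integral is at most $n$ has measure at most $n\varepsilon^2$. All such points in the support are covered by $O(1/\varepsilon)$ of these intervals, and we let $\varepsilon\to0$.

\begin{prop}\label{subprop}
Let $F$ be square, and fix $i$.
\begin{enumerate}
\item[(1)] We have $e_iF\subset L^2(\mu_i)\otimes p_iF$.
\item[(2)] If $F$ contains no eigenvector of $a_i$ and $1_{\Theta_i}(a_i)F=0$, then $F\subset K_i$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $k\in p_iK$ be orthogonal to $p_iF$. Then $k\perp F$, so $\Pi_ik=\Pi k=0$ by Proposition \ref{count}(2). The range of $\Pi_i$ contains $e_iF$ and is invariant under $a_i$. Thus $e_iF$ is orthogonal to $g(a_i)k$ for every polynomial $g$, which proves (1).

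(2) Fix $v\in F$. By (1), $F_i(x)\subset p_iF$ for almost every $x$. Apply Proposition \ref{count}(2) to a basis of $p_iF$. We find that, for almost every $x$ and all $k\in p_iF$, the vector $\Pi k$ lies in $K_i$ and $(\Pi k)_i(x)$ is the projection of $k$ onto $F_i(x)$. Take $k=v_i(x)$. Then the function representing $v-\Pi k\in F$ vanishes at $x$, and Proposition \ref{count}(3) gives
$$
v-\Pi v_i(x)=(a_i-x)u_x,\qquad u_x\in F^i.
$$
Since $F$ contains no eigenvector of $a_i$, compactness provides $c>0$ such that $\|(a_i-x)u\|\ge c\|u\|$ for all $u\in F^i$ and all $x$ in the support of $\mu_i$. Hence $c\|u_x\|\le\|v\|+\|v_i(x)\|$.

Let $\nu$ be the spectral measure of $a_i$ in the vector $(1-e_i)v$. We have $(1-e_i)v=(a_i-x)(1-e_i)u_x$, and so
$$
\int\frac{d\nu(\theta)}{(\theta-x)^2}\le\|u_x\|^2\le c^{-2}(\|v\|+\|v_i(x)\|)^2
$$
for almost every $x$. The right side is $\mu_i$-integrable. By Tonelli's theorem, $\nu$ is concentrated on $\Theta_i$. On the other hand, $\nu(\Theta_i)=\|(1-e_i)1_{\Theta_i}(a_i)v\|^2=0$. Thus $v=e_iv$.
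\end{proof}

\begin{cor}\label{regular}
Let $Q$ be a root, and suppose that $Q\xi=s\xi$ with $s\in\R\setminus\cE_Q$. If $1_{\Theta_i}(a_i)\cP\xi=0$ for every $i$, then $\xi$ is regular.
\end{cor}

\begin{proof}
We may assume that $\xi\ne0$. An eigenvector of $a_i$ in $\cP\xi$ would span a square subspace. By Proposition \ref{linear}, $\xi$ would then be an eigenvector of $a_i$, and $X_i-\lambda\in\cP(Q-s)$ for some $\lambda$. This is impossible because $Q\notin\C[X_i]$. Now apply Proposition \ref{subprop}(2) to $\cP_m\xi$ for all large $m$.
\end{proof}

It is convenient to express \eqref{subord} in terms of the operators
$$
S_\alpha=\varphi_{i,k}(a_i)p_i,\qquad\alpha=(i,k),\quad1\le i\le d,\quad k\ge1.
$$
By \eqref{rel}, the range of $S_{(i,k)}$ lies in $q_iK$, and $S_\beta^*S_{(i,k)}$ equals $p_i$ if $\beta=(i,k)$ and $0$ otherwise. We write $S_u$ for the product associated to a finite, possibly empty, sequence $u$ of indices.

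\begin{prop}\label{coinv}
Let $\xi$ be a regular vector that is cyclic for $\cC$, and suppose that $h_0\xi=0$ for some nonzero $h_0\in\cP_m$. Set $L=\sum_iq_i\cP_m\xi$. Then $\xi\in L$, $S_\alpha^*L\subset L$ for every $\alpha$, and the spaces $S_uL$ span a dense subspace of $K$. Moreover, $K_i=K$ for every $i$, and $\sum_\alpha S_\alpha S_\alpha^*=1$ strongly.
\end{prop}

\begin{proof}
The space $F=\cP_m\xi$ is square. It satisfies \eqref{subord}, by regularity and Proposition \ref{subprop}(1). By Proposition \ref{count}(1), $F\subset L$, so $p_iF\subset L$ as well. For $v\in F$, \eqref{subord} gives
$$
S_{(i,k)}^*v\in p_iF\subset L,\qquad q_iv=\sum_{k\ge1}S_{(i,k)}S_{(i,k)}^*v.
$$
Since $S_{(i,k)}^*q_j=\delta_{ij}S_{(i,k)}^*$, the space $L$ is invariant under each $S_\alpha^*$.

Let $K'$ be the closed span of the spaces $S_uL$. It is invariant under each $q_i$, we have $\sum_iq_i=1$ on $K'$, and $q_iK'=\bigoplus_{k\ge1}\varphi_{i,k}(a_i)p_iK'$. Thus $K'=L^2(\mu_i)\otimes p_iK'$, which is invariant under $a_i$. Since $\xi\in K'$ is cyclic, $K'=K$. The remaining assertions follow from this description of $K'$.
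\end{proof}

\section{Main results and example}\label{sec:main}

\begin{thm}\label{main}
Assume {\rm(A1)--(A3)}, and let $Q$ be a root of $P$. Every amenable subalgebra of $M$ that contains $P(a)$ is contained in $W^*(Q(a))$. In particular, $W^*(Q(a))$ is maximal amenable in $M$, and
$$
\{y\in M:yP(a)=P(a)y\}=W^*(Q(a)).
$$
\end{thm}

The last assertion follows from the first, since a selfadjoint element commuting with $P(a)$ generates with it an abelian algebra. If $P$ is indecomposable, we can take $Q=P$.

\begin{thm}\label{conj}
Assume {\rm(A1)} and {\rm(A2)}, and let $Q,Q'$ be indecomposable polynomials satisfying {\rm(A3)}. The following are equivalent:
\begin{enumerate}
\item[(1)] $uW^*(Q(a))u^*=W^*(Q'(a))$ for some unitary $u\in M$.
\item[(2)] There exist real numbers $\alpha\ne0$ and $\beta$ such that $Q(Y)$ and $\alpha Q'(Y)+\beta$ have the same characteristic polynomial for every $N$ and every $Y\in M_N(\C)^d$.
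\item[(3)] There exist real numbers $\alpha\ne0$ and $\beta$, and a nonzero $R\in\cP$, such that $QR=R(\alpha Q'+\beta)$.
\end{enumerate}
\end{thm}

\begin{rem}
The restriction to polynomials in at least two variables is natural. If $P\in\C[X_i]$ is not constant, every amenable subalgebra containing $P(a)$ lies in $M_i$ by \cite{BH}, and the question becomes one about $M_i$. In particular, when $M_i=W^*(a_i)$ for all $i$, the conclusion of Theorem \ref{main} holds for every nonconstant selfadjoint polynomial.
\end{rem}

The next result says that, on average, an eigenvector of $Q(A_N)$ remembers nothing but its eigenvalue. It applies almost surely to the unitarily invariant and Wigner models of \cite{BBC} when the limiting distributions have no atoms. See \cite{BLS} for results of this type on Schreier graphs.

\begin{cor}\label{QE}
Let $Q$ be indecomposable and satisfy {\rm(A3)}. Let $A_N$ be $d$-tuples of Hermitian $N\times N$ matrices that converge in distribution to $a$. For every $O\in\cP$ and every $\varepsilon>0$, there is a polynomial $g\in\C[x]$ such that
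$$
\limsup_{N\to\infty}\frac1N\sum_{j=1}^N\big|\langle O(A_N)v_{N,j},v_{N,j}\rangle-g(\lambda_{N,j})\big|^2\le\varepsilon
$$
for every choice of orthonormal bases $(v_{N,j})_j$ with $Q(A_N)v_{N,j}=\lambda_{N,j}v_{N,j}$.
\end{cor}

\begin{proof}
The map $y\mapsto Q(a)y-yQ(a)$ is bounded and selfadjoint on $L^2(M_0)$. Its kernel is the closure of the relative commutant of $Q(a)$, that is, of $W^*(Q(a))$. The closure of its range is the orthogonal complement of the kernel. We can therefore write $O=g(Q)+Qh-hQ+r$, with $h,r\in\cP$ and $\|r(a)\|_2^2\le\varepsilon$. The commutator has zero diagonal in an eigenbasis of $Q(A_N)$. Hence the average in the statement is at most $\frac1N\Tr((r^*r)(A_N))$, which tends to $\|r(a)\|_2^2$.
\end{proof}

For an example, note that $P$ is indecomposable whenever its homogeneous part of highest degree is not a scalar multiple of a proper power. Thus each of the operators
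$$
a_1+a_2,\qquad i(a_1a_2-a_2a_1),\qquad a_1a_2+a_2a_1+a_2^2,\qquad a_1a_2^2a_1
$$
generates a maximal amenable subalgebra of $M$, whatever the nonatomic distributions may be. The last of these algebras is conjugate to $W^*(a_2a_1^2a_2)$, as one sees by taking $R=X_1X_2$. The algebras generated by the commutator and the anticommutator are not conjugate, because Theorem \ref{conj}(2) fails for $N=1$. For $P=\sum_it_iX_i$, with at least two nonzero coefficients, we recover the theorem of \cite{BP} for finitely many semicircular variables. Taking $a_i=u_i+u_i^*$ instead, we recover the theorem of \cite{CFRW} on the radial algebra, now with arbitrary weights.

\section{Outline of the proofs}

Let $B$ be an amenable subalgebra containing $P(a)$. We decompose the space provided by Lemma \ref{gns} over the spectrum of $\rho(P(a))$. The vector $\Xi$ becomes a field of eigenvectors $\xi_t$ of $P$, and each $b\in B$ gives a field of vectors $b_t$.

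In Section \ref{sec:am} we use subordination to show that $B\subset M_0$ and that $b_t$ is a sum of eigenvectors of $P$. Section \ref{sec:rig} shows that the closure of $\cP\xi_t$ contains only the obvious eigenvectors, namely those in $\C[Q]\xi_t$. Together, these facts give $b\in W^*(Q(a))$. Theorem \ref{conj} is deduced from the same facts in Section \ref{sec:conj}.

\section{Rigidity of eigenvectors}\label{sec:rig}

We begin with a maximum principle.

\begin{prop}\label{max}
Let $F\subset K$ be a square subspace consisting of regular vectors, and let $T$ be a bounded operator that commutes with $\cC$. Then $\|Tv\|\le\|T|_F\|\,\|v\|$ for every $v$ in the span $\cP F$.
\end{prop}

\begin{proof}
Let $H$ and $H_i(x)$ be the compressions of $T^*T$ to $F$ and to $F_i(x)$. For $r>0$, set $T_r=(1+rT^*T)^{1/2}$. The space $T_rF$ is square by Lemma \ref{stable}, and $(T_rF)_i(x)=T_rF_i(x)$. Denote by $\Pi^r$ and $\Pi_i^r$ the projections associated to $T_rF$ in Section \ref{sec:lin}.

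If $V$ is an isometry with range $F$, then $\Pi^r=T_rV(V^*T_r^2V)^{-1}V^*T_r$. Thus
$$
\Tr(\Pi^rT_r^{-2})=\Tr(1+rH)^{-1}.
$$
The same formula holds with $F_i(x)$ and $H_i(x)$ in place of $F$ and $H$. The operator $p_i\Pi_i^rp_i$ is the integral of the projections onto $T_rF_i(x)$, and it equals $p_i\Pi^rp_i$ by Proposition \ref{count}(2). Since $p_i$ commutes with $T_r$, we obtain
$$
\int\Tr(1+rH_i(x))^{-1}\,d\mu_i(x)=\Tr(p_i\Pi^rT_r^{-2}).
$$
We sum over $i$ and use Proposition \ref{count}(1):
$$
\sum_i\int\Tr(1+rH_i(x))^{-1}\,d\mu_i(x)=(d-1)\Tr(1+rH)^{-1},\qquad r>0.
$$
Expand both sides in powers of $r$. The eigenvalue counting measures of the operators $H_i(x)$, integrated over $x$ and summed over $i$, have the same moments as $d-1$ times the eigenvalue counting measure of $H$. These two measures have compact support, so they are equal. In particular, $H_i(x)\le\|H\|=\|T|_F\|^2$ for almost every $x$.

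It follows that $\|Tv\|\le\|T|_F\|\,\|v\|$ on the range of $\Pi_i$. This range contains $F+a_iF$, because $F\subset K_i$. The space $F+a_iF$ is again square and consists of regular vectors, so the argument can be repeated. Every vector of $\cP F$ is reached after finitely many steps.
\end{proof}

\begin{prop}\label{rigid}
Let $Q,Q'$ be roots, and let $s\in\R\setminus\cE_Q$ and $s'\in\R\setminus\cE_{Q'}$. Let $\xi$ be a nonzero regular vector with $Q\xi=s\xi$, and let $\eta$ be a nonzero vector in $\overline{\cP\xi}$ with $Q'\eta=s'\eta$. Then
\begin{equation}\label{iso}
\cP/\cP(Q-s)\cong\cP/\cP(Q'-s').
\end{equation}
If $Q'=Q$, then $s'=s$ and $\eta\in\C\xi$.
\end{prop}

\begin{proof}
Let $m$ be the larger of the two degrees, and set $F=\cP_m\xi$ and $F'=\cP_m\eta$. These spaces are square and consist of regular vectors. The same is true of $F\oplus F'$ in the $\cC$-space $K\oplus K$.

Let $T$ be the projection of $K\oplus K$ onto the diagonal. It commutes with $\cC$, and it fixes the vector $(\eta,\eta)$, which lies in the closure of $\cP(F\oplus F')$. By Proposition \ref{max}, the restriction of $T$ to $F\oplus F'$ has norm $1$. Since this space is finite dimensional, $F\cap F'\ne0$. The intersection is square, so it contains both $\xi$ and $\eta$ by Proposition \ref{linear}. Thus
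\begin{equation}\label{same}
\eta\in F,\qquad\cP\eta=\cP\xi.
\end{equation}
The description of the annihilators in Proposition \ref{linear} now gives \eqref{iso}.

Suppose that $Q'=Q$. By Lemma \ref{fitting}, $\det(Q(Y)-s)=c_N\det(Q(Y)-s')$. Let $N$ be large and odd. By Theorem \ref{known}(4), the homogeneous part of highest degree of both determinants is $\det Q_{\rm top}(Y)$, where $Q_{\rm top}$ is the corresponding part of $Q$. Hence $c_N=1$. Setting $Y=0$ gives $(Q(0)-s)^N=(Q(0)-s')^N$, and so $s=s'$.

Finally, let $W$ be the kernel of $Q-s$ in $\overline{\cP\xi}$. By \eqref{same}, $W\subset F$, and each nonzero vector of $W$ generates $\cP\xi$. The map $\phi(h\xi)=h\eta$ is a well-defined endomorphism of the module $\cP\xi$, and it preserves the finite dimensional space $W$. It therefore has an eigenvector in $W$. That eigenvector generates the module, so $\phi$ is a scalar and $\eta\in\C\xi$.
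\end{proof}

\section{Amenable subalgebras}\label{sec:am}

In this section we prove Theorem \ref{main}. Fix an amenable subalgebra $B$ containing $P(a)$, and let $\cK$, $\rho$, $\Xi$ be as in Lemma \ref{gns}. Denote by $\mu$ the distribution of $P(a)$. A separable subspace of $\cK$ that is invariant under $\cC$ and $\rho(P(a))$ is a direct integral $\int^\oplus K_t\,d\mu(t)$ of separable $\cC$-spaces, on which $\rho(P(a))$ acts as multiplication by $t$; see \cite[Section IV.8]{Tak}. The Borel functional calculus is computed fiber by fiber, and by \eqref{ei} so are the projections $e_i$.

The following two lemmas are stated so that they also apply in Section \ref{sec:conj}.

\begin{lemma}\label{ae}
Suppose that $y\in M$ and $P'(a)y=yg(P(a))$, where $P'$ satisfies {\rm(A3)} and $g$ is a bounded real Borel function. Then $y\Xi$ is regular. In particular, $\Xi$ is regular.
\end{lemma}

\begin{proof}
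Decompose the closed subspace generated by $y\Xi$ under $\cC$ and $\rho(P(a))$, and let $y_t$ be the fibers of $y\Xi$. The hypothesis gives $P'y_t=g(t)y_t$ almost everywhere. Let $Q'$ be a root of $P'$. For every $h\in\cP$, \eqref{null} and Theorem \ref{known}(5) give
\begin{align*}
\int\|1_{\Theta_i}(a_i)hy_t\|^2\,d\mu(t)&=\|1_{\Theta_i}(a_i)h(a)y\|_2^2=0,\\
\int\|1_{\cE_{Q'}}(Q'(a))y_t\|^2\,d\mu(t)&=\|1_{\cE_{Q'}}(Q'(a))y\|_2^2=0.
\end{align*}
For almost every $t$, the integrands vanish for all $i$ and all monomials $h$. Since $P'$ is a polynomial in $Q'$, the vector $y_t$ is then a finite sum of eigenvectors of $Q'$. These belong to $\C[Q']y_t$, and their eigenvalues lie outside $\cE_{Q'}$. Each of them is regular by Corollary \ref{regular}. Hence $y_t$ is regular for almost every $t$, and so is $y\Xi$. The last assertion is the case $y=1$, $P'=P$.
\end{proof}

\begin{lemma}\label{inside}
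If $y\in M$ and $y\Xi$ is regular, then $y\in M_0$. In particular, $B\subset M_0$.
\end{lemma}

\begin{proof}
Call $z\in M_i$ \emph{external} if $E_{W^*(a_i)}(z)=0$. The space $L^2(M)\ominus L^2(M_0)$ is the closed span of the elements $h_1(a)z_1\cdots z_nh_2(a)$, where $h_1,h_2\in\cP$ and $z_1\cdots z_n$ is a reduced word, $n\ge1$, whose first and last letters are external. The vectors $h_2\Xi$ and $h_1^*y\Xi$ are regular. It therefore suffices to prove that $\langle z_1\cdots z_nv,v'\rangle=0$ for all regular $v,v'\in\cK$.

Let $z\in M_i$ be external. By \eqref{rel}, $p_ig_1(a_i)zg_2(a_i)p_i=0$ for all polynomials $g_1,g_2$. Thus $z\cK_i$ is orthogonal to $\cK_i$, and in particular $z\cK_i\subset q_i\cK$. This settles the case $n=1$. For $n\ge2$, write $z_k\in M_{i_k}$. An element of $M_j$ of trace zero maps $p_j\cK$ into $q_j\cK$, and $q_i\le p_j$ for $i\ne j$. Hence $z_2\cdots z_nv\in q_{i_2}\cK$, whereas $z_1^*v'\in q_{i_1}\cK$. These vectors are orthogonal.

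If $b\in B$, then $b\Xi=\rho(b)\Xi$ is regular because $\rho(b)$ commutes with $\cC$.
\end{proof}

From now on, $K=\overline{\cC\Xi}$. This space contains $M_0\Xi$, so it is invariant under $\rho(B)$. Write
$$
K=\int^\oplus K_t\,d\mu(t),\qquad\Xi=\int^\oplus\xi_t\,d\mu(t),
$$
and let $y_t$ denote the fibers of $y\Xi$ for $y\in M_0$. Approximating $y$ by polynomials shows that $y_t\in\overline{\cP\xi_t}$ almost everywhere. Choose a Borel set $\Omega$ of full $\mu$-measure such that, for $t\in\Omega$, $\xi_t$ is a regular cyclic unit vector of $K_t$ and $P\xi_t=t\xi_t$.

Let $m=\deg P$ and $n=d\dim\cP_m$. Proposition \ref{coinv} provides subspaces $L_t\subset K_t$, $t\in\Omega$, of dimension at most $n$. The Gram--Schmidt process gives a measurable family of partial isometries $V(t)\colon\C^n\to K_t$ with range $L_t$. Set $C_\alpha(t)=V(t)^*S_\alpha^*V(t)\in M_n(\C)$. Then
\begin{equation}\label{kraus}
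S_\alpha^*V(t)=V(t)C_\alpha(t),\qquad\sum_\alpha C_\alpha(t)^*C_\alpha(t)=V(t)^*V(t)\le1.
\end{equation}
After discarding a null set, we may assume that the functions $C_\alpha$ are Borel. Define linear maps on $M_n(\C)$ by
$$
\Psi_{t,t'}(Y)=\sum_\alpha C_\alpha(t)^*YC_\alpha(t').
$$
The role of the outlier equation is played by the equation defining the Borel set
$$
Z=\{(t,t')\in\Omega\times\Omega:\det(\mathrm{Id}-\Psi_{t,t'})=0\}.
$$

\begin{lemma}\label{countable}
If $(t,t')\in Z$, then $t'$ is an eigenvalue of $P(a)$ on $K_t$. In particular, the section $Z_t=\{t':(t,t')\in Z\}$ is countable for every $t\in\Omega$.
\end{lemma}

\begin{proof}
Choose $Y\ne0$ with $\Psi_{t,t'}(Y)=Y$, and set $U_0=V(t)YV(t')^*$. Then $V(t)^*U_0V(t')=Y$. For bounded $U\colon K_{t'}\to K_t$, define $\Lambda(U)=\sum_\alpha S_\alpha US_\alpha^*$. This map is contractive and weak$^*$ continuous. By \eqref{kraus},
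$$
V(t)^*\Lambda(U)V(t')=\Psi_{t,t'}\big(V(t)^*UV(t')\big).
$$
Let $U$ be a weak$^*$ cluster point of the Ces\`aro averages of $\Lambda^k(U_0)$. Then $\Lambda(U)=U$ and $V(t)^*UV(t')=Y$, so $U\ne0$.

The equation $U=\Lambda(U)$ implies that
$$
q_iU=\sum_{k\ge1}S_{(i,k)}US_{(i,k)}^*=Uq_i,\qquad US_{(i,k)}=S_{(i,k)}Up_i=S_{(i,k)}U.
$$
Thus $Ug(a_i)p_i=g(a_i)p_iU$ for every polynomial $g$. Since $(K_{t'})_i=K_{t'}$, we conclude that $Ua_i=a_iU$. Hence $U$ intertwines the two representations of $\cC$. The vector $\xi_{t'}$ is cyclic, so $U\xi_{t'}$ is a nonzero eigenvector of $P(a)$ with eigenvalue $t'$. A selfadjoint operator on a separable space has only countably many eigenvalues.
\end{proof}

\begin{lemma}\label{support}
The set $(\Omega\times\Omega)\setminus Z$ can be covered by countably many Borel rectangles $I\times J$ such that $1_J(P(a))\,b\,1_I(P(a))=0$ for every $b\in B$.
\end{lemma}

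\begin{proof}
Regard the column $C(t)=(C_\alpha(t))_\alpha$ as a contraction from $\C^n$ to $\C^n\otimes\ell^2$. Such contractions form a separable metric space. Fix $(t_0,t_0')\in(\Omega\times\Omega)\setminus Z$. Let $c$ be the norm of the map $(\mathrm{Id}-\Psi_{t_0,t_0'})^{-1}\otimes\mathrm{Id}$ on $M_n(\C)\otimes\mathcal B(L^2(\mu))$. Choose $\varepsilon>0$ with $2c\varepsilon<1$, and set
$$
I=\{t\in\Omega:\|C(t)-C(t_0)\|<\varepsilon\},\qquad J=\{t'\in\Omega:\|C(t')-C(t_0')\|<\varepsilon\}.
$$
By the Lindel\"of property, countably many of these rectangles cover $(\Omega\times\Omega)\setminus Z$.

Fix $b\in B$, and set $T=\rho(1_J(P(a))\,b\,1_I(P(a)))$. This operator commutes with $\cC$ on $K$, and $T=1_IT1_J$, where $1_I$ and $1_J$ now act as diagonal operators. Let $V\colon L^2(\mu;\C^n)\to K$ be the direct integral of the operators $V(t)$, and set $Y=V^*TV$. Since $T=\sum_\alpha S_\alpha TS_\alpha^*$, \eqref{kraus} gives
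$$
Y=\sum_\alpha C_\alpha^*YC_\alpha=C^*(Y\otimes1)C,
$$
where $C_\alpha$ and $C$ denote multiplication operators. We have $Y=1_IY1_J$. Replacing $C^*$ by $C(t_0)^*$ on the left and $C$ by $C(t_0')$ on the right therefore changes the last expression by at most $2\varepsilon\|Y\|$ in norm. It follows that $\|Y\|\le2c\varepsilon\|Y\|$, and so $Y=0$.

The range of $V$ contains $\Xi$ and is invariant under each $S_\alpha^*$. For $v$ in this range and every $u$, we have $\langle T\Xi,S_uv\rangle=\langle TS_u^*\Xi,v\rangle=0$, because $V^*TV=0$. The vectors $S_uv$ are total in $K$ by Proposition \ref{coinv}. Thus $T\Xi=0$, which is the desired conclusion.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
Fix $b\in B$. Let $\nu_t$ be the spectral measure of $P(a)$ on $K_t$ in the vector $b_t$. The measure $d\kappa(t,t')=d\nu_t(t')\,d\mu(t)$ satisfies
$$
\kappa(I\times J)=\|1_J(P(a))\,b\,1_I(P(a))\|_2^2.
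$$
Both marginals of $\kappa$ are absolutely continuous relative to $\mu$, so $\kappa$ is concentrated on $\Omega\times\Omega$. By Lemma \ref{support}, it is concentrated on $Z$. By Lemma \ref{countable}, $\nu_t$ is purely atomic for almost every $t$. Since $P=f(Q)$ and $f$ is finite-to-one, $b_t$ is a convergent sum of eigenvectors of $Q(a)$.

Set $y=b-E_{W^*(Q(a))}(b)$. The fibers of $E_{W^*(Q(a))}(b)\Xi$ lie almost everywhere in the finite dimensional space $\C[Q]\xi_t$. Also $\tau(1_I(P(a))Q(a)^ky)=0$ for all Borel sets $I$ and all $k\ge0$. For almost every $t$, then, $y_t$ is a sum of eigenvectors of $Q(a)$ and is orthogonal to $\C[Q]\xi_t$. As in the proof of Lemma \ref{ae}, we may assume that $1_{\cE_Q}(Q(a))$ annihilates $y_t$ and $\xi_t$.

Fix such a $t$, with $y_t\in\overline{\cP\xi_t}$. Write $\xi_t=\xi^1+\cdots+\xi^r$, where the $\xi^j\in\C[Q]\xi_t$ are eigenvectors of $Q(a)$ with distinct eigenvalues. These vectors are regular. Let $\eta$ be the projection of $y_t$ onto an eigenspace of $Q(a)$. Then $\eta\in\overline{\cP\xi_t}$, and $\eta\perp\xi^j$ for every $j$.

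The space $\overline{\cP\xi^j}$ reduces $Q(a)$, so the projection of $\eta$ onto it lies in the same eigenspace. By Proposition \ref{rigid}, this projection is a multiple of $\xi^j$, and hence it is zero. The spaces $\cP\xi^j$ span $\cP\xi_t$, so $\eta=0$. We conclude that $y_t=0$ almost everywhere. Therefore $y=0$ and $b\in W^*(Q(a))$.
\end{proof}

\section{Unitary conjugacy}\label{sec:conj}

\begin{proof}[Proof of Theorem {\rm\ref{conj}}]
The polynomials $Q$ and $Q'$ are their own roots. Assume (1). There is a bounded real Borel function $g$ such that $Q'(a)u=ug(Q(a))$. We use the notation of Section \ref{sec:am} with $P=Q$ and $B=W^*(Q(a))$. By Lemmas \ref{ae} and \ref{inside}, $u\in M_0$. For almost every $t$, the fiber $u_t$ is a unit vector in $\overline{\cP\xi_t}$ satisfying $Q'u_t=g(t)u_t$. Moreover, $t\notin\cE_Q$ and $g(t)\notin\cE_{Q'}$ almost everywhere, by Theorem \ref{known}(5). Proposition \ref{rigid} and Lemma \ref{fitting} show that, for all $t$ in an infinite set $\Omega'$ and all $N$,
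$$
\det(Q(Y)-t)=c_N(t)\det(Q'(Y)-g(t)),\qquad Y\in M_N(\C)^d,
$$
with $c_N(t)\ne0$.

For large $N$, comparison of the homogeneous parts of highest degree shows that $c_N(t)=c_N$ does not depend on $t$. Setting $Y=0$ gives
$$
(Q(0)-t)^N=c_N(Q'(0)-g(t))^N,\qquad t\in\Omega'.
$$
Using one large odd value of $N$, we find a real $\alpha\ne0$ such that $Q(0)-t=\alpha(Q'(0)-g(t))$ on $\Omega'$. Then $c_N=\alpha^N$ for every large $N$. With $\beta=Q(0)-\alpha Q'(0)$, we obtain
$$
\det(Q(Y)-t)=\det(\alpha Q'(Y)+\beta-t)
$$
for infinitely many $t$, hence for all $t$. This proves (2) for large $N$. For the other values of $N$, replace $Y$ by $Y\oplus0$ and cancel the common power of $Q(0)-t$.

The implication from (2) to (3) is Theorem \ref{known}(3). Finally, assume (3). By Theorem \ref{known}(5), $R(a)^*R(a)$ has trivial kernel, so the polar part $v$ of $R(a)$ is a unitary in $M$. Since $R(a)$ intertwines two selfadjoint operators, so does $v$. Thus $Q(a)=v(\alpha Q'(a)+\beta)v^*$, and (1) holds with $u=v^*$.
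\end{proof}

\end{document}
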